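\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}

\newcommand{\ra}{\rightarrow}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\ocK}{{\overline{\mathcal K}}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\Pic}{\mathrm{Pic}}

\title{Recognizing limits of curves on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Let $C$ be a smooth projective complex curve of genus $g$ and gonality $\gamma$,
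with Wahl map
$$\Phi_C:\textstyle\bigwedge^2H^0(K_C)\ra H^0(3K_C),\qquad
x\wedge y\mapsto x\,dy-y\,dx.$$
Let $\cW_g\subset\cM_g$ be the closed locus where $\Phi_C$ is not surjective.
Let $\cK_g$ be the locus of curves lying on a K3 surface, in a class
that need not be primitive, and $\ocK_g$ its closure in $\cM_g$.
Wahl proved that $\ocK_g\subset\cW_g$ \cite{Wahl87,BM}. Following suggestions of
Mukai and Voisin \cite{Voisin}, he conjectured that every Petri general curve in $\cW_g$ lies on a K3
surface \cite{Wahl97}. Arbarello, Bruno, and Sernesi \cite{ABS} showed that such a curve
belongs to $\ocK_g$ when $g\ge 12$. One cannot avoid passing to the closure \cite{AB}.

This leaves two questions. How far into the Brill-Noether strata do $\ocK_g$ and $\cW_g$ agree?
Which Brill-Noether general curves are added in the closure?
Hassett and Tschinkel \cite{HT} study K3 extensions over such strata in genus $7$ and $11$,
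and discuss whether the ambient K3 surface survives when the curve specializes.

We answer the first question sharply in terms of the gonality, and the second for $g\ge16$:
\begin{itemize}
\item If $\gamma>(g+15)/4$, then $C\in\ocK_g$ if and only if $\Phi_C$ is not surjective.
This fails for $\gamma=(g+15)/4$ in infinitely many genera
(Theorem~\ref{theo:main} and Proposition~\ref{prop:sharp}).
\item The counterexamples are spectral curves of Hitchin systems. For $g\ge572$ and
$\gamma>(g+104)/10$, every curve in $\cW_g\setminus\ocK_g$ is a spectral cover of degree at most four
(Theorem~\ref{theo:spectral}).
\item A Brill-Noether general curve of genus $g\ge16$ belongs to $\cW_g$ if and only if it lies on a
K3 surface, is a Du Val curve, or is a Treibich curve (Theorem~\ref{theo:BN}). For $g>37$ this determines
exactly which Brill-Noether general curves lie on K3 surfaces (Corollary~\ref{coro:K3}).
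\end{itemize}
The Petri condition removes a divisor from $\cM_g$; the hypothesis of the first
statement removes a locus of codimension about $g/2$. It holds for all curves of
maximal gonality and genus $g\ge11$.

We start from the extension theorem of \cite{Wahl97,ABS}, which places a curve of $\cW_g$ on a K3
surface or on a ruled surface. In the ruled case, adjunction yields a concave piecewise linear function
with integral $g-1$, from which we read off linear series on $C$. Large gonality then
forces either large area or a surface that we can deform to a K3 surface together with the curve.

\section{Geometric background}
\label{S:GB}

We rely on the following result. The first assertion combines theorems of Wahl
\cite{Wahl97} and Arbarello, Bruno, and Sernesi \cite{ABS}; the second is due to Epema \cite{Epema}.

\begin{theo} \label{theo:ABS}
Let $C$ have genus $g\ge11$ and Clifford index at least three. Then $C\in\cW_g$ if and only if its
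canonical model is a hyperplane section of a surface $\overline S\subset\bP^g$ that is not a cone.
Such a surface is normal. Its minimal resolution is either a K3 surface, or a birationally ruled
surface with an effective anticanonical divisor lying over the singular points of $\overline S$.
\end{theo}

The hypothesis on the Clifford index holds when $\gamma\ge6$ \cite{CM}.

An {\em anticanonical triple} $(S,Z,C)$ consists of a smooth projective surface $S$, birationally ruled
over a curve $B$ of genus $q$, a divisor $Z\in|-K_S|$, and a smooth connected curve $C\subset S\setminus Z$
of genus $g>\max(q,1)$. The divisor $Z$ may be reducible and nonreduced. Adjunction gives $C^2=2g-2$,
so $K_S^2<0$ by the Hodge index theorem. The triple is {\em minimal} if $C$ meets every $(-1)$-curve.
We can always arrange this by blowing down.

\begin{prop} \label{prop:triple}
Suppose $g\ge11$ and $\gamma\ge6$. Then $C\in\cW_g$ if and only if $C$ lies on a K3 surface or belongs to
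an anticanonical triple.
\end{prop}
\begin{proof}
Suppose the resolution $S\ra\overline S$ in Theorem~\ref{theo:ABS} is ruled. Since $\overline S$ is smooth
along $C$, we have $C\cap Z=\emptyset$. If $q\ge g$ then $C$ is a section of the ruling. The general fibers
then map to lines through the point to which a horizontal component of $Z$ is contracted,
and $\overline S$ is a cone. Thus $q<g$.

Conversely, take a triple. A component of $Z$ dominates $B$, so $H^1(\cO_S)\ra H^1(\cO_Z)$ is injective and
$h^0(\cO_Z)=1+h^1(K_S)=1+q$. Kawamata-Viehweg vanishing and the sequence
$$0\ra\cO_S(K_S+C)\ra\cO_S(C)\ra\cO_Z\ra0$$
give
\begin{equation} \label{eqn:h0}
h^0(\cO_S(C))=(g-q)+(1+q)=g+1.
\end{equation}
Hence $|C|$ cuts out the complete canonical series on $C$. By Noether's theorem it maps $S$ birationally
onto a surface in $\bP^g$ having the canonical curve as a hyperplane section. This is not a cone,
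as $q<g$.
\end{proof}

Two explicit families of curves belong to triples:
\begin{itemize}
\item A {\em Du Val curve} is a smooth connected curve in the class
$$3gH-g(E_1+\cdots+E_8)-(g-1)E_9$$
on the blow-up of $\bP^2$ at nine points, possibly infinitely near.
\item A {\em Treibich curve} is a smooth connected curve numerically equivalent to $gJ+f$ on a
$\bP^1$-bundle of invariant $e=0$ over an elliptic curve. Here $f$ is a fiber and $J$ a section with $J^2=0$.
\end{itemize}
Indeed, both surfaces carry an effective anticanonical divisor. It cannot contain $C$, as
$h^0(K+C)\ge2$ for $g\ge3$, and one or two blow-ups separate it from $C$.
Each family contains Brill-Noether general curves of every genus \cite{ABFS,Treibich,FT},
as does $\cK_g$ \cite{Laz}. Our second definition includes the curves of Treibich and Verdier, shown to lie in
$\ocK_g$ in \cite{Sernesi}, and their analogues on decomposable ruled surfaces \cite{FT}.
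For Petri general curves, \cite{ABS} reduces the possible ruled extensions to a short list of
candidates, using the pencil of cubics through eight points of highest multiplicity.
We use this pencil as well.

Our K3 surfaces will come from Friedman's smoothing theorem. A {\em $d$-semistable K3 surface of type II}
is a normal crossings chain of smooth surfaces, rational at the ends and elliptic ruled in between,
meeting along elliptic curves. The double curves on each component form an anticanonical divisor,
and the two normal bundles of each double curve are dual.

\begin{theo} \cite[Thm.~5.10]{Friedman} \label{theo:Friedman}
The versal deformation space of such a surface has a smooth component $V$ of dimension $20$.
The $d$-semistable locally trivial deformations form a smooth hypersurface $V'\subset V$, and
the fibers over $V\setminus V'$ are smooth K3 surfaces.
\end{theo}

\section{Adjunction and area}
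\label{S:area}

Fix a minimal triple $(S,Z,C)$. We apply the classical adjunction process to it. For the analogy between this
process and the geometry of lattice polygons, see \cite{HS,Lubbes}.

\begin{prop} \label{prop:MMP}
There are blow-ups $S=S_r\ra\cdots\ra S_0$, with centers $p_i\in S_{i-1}$, and a rational number $t_0>0$ with the
following properties. Write $K_i$, $Z_i$, $C_i$ for the images of $K_S$, $Z$, $C$ on $S_i$, and
$m_i$ for the multiplicity of $C_{i-1}$ at $p_i$. Put $m_0=t_0$ and $m_{r+1}=0$. Then
$$m_0\ge m_1\ge\cdots\ge m_r>0,$$
the class $C_i+tK_i$ is nef for $m_{i+1}\le t\le m_i$, and either
\begin{itemize}
\item $S_0$ is a $\bP^1$-bundle over $B$ with fiber $f$, and $C_0+t_0K_0\equiv bf$ with $b\ge0$; or
\item $S_0=\bP^2$ and $C_0+t_0K_0\equiv0$.
\end{itemize}
\end{prop}
\begin{proof}
Start with $S$ and $t=0$. Suppose that $C+tK$ is nef on the current surface. Each $K$-negative
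extremal ray is generated by a curve $\Gamma$ with $1\le-K\cdot\Gamma\le3$. The ratios
$C\cdot\Gamma/(-K\cdot\Gamma)$ lie in $\frac16\bZ$, so they have a minimum $t'\ge t$.
By the cone theorem $C+t'K$ is nef. Contract a ray achieving the minimum. If it is generated by a
$(-1)$-curve, then $t'$ is the multiplicity of the image of $C$ at the resulting point,
$C+t'K$ descends to a nef class, and we continue. Otherwise we are in one of the two listed cases.
Minimality gives $m_r>0$.
\end{proof}

Since $Z_i$ is effective and anticanonical, $p_i$ lies on $Z_{i-1}$. Define
$$u(t)=-K_i\cdot(C_i+tK_i),\qquad m_{i+1}\le t\le m_i.$$

\begin{prop} \label{prop:area}
The function $u$ on $[0,t_0]$ is continuous, nonnegative, concave, and piecewise linear with integer slopes.
We have $u(0)=0$ and
$$g-1=\int_0^{t_0}u(t)\,dt.$$
If $q\le1$ then $t_0\ge1$ and $u(1)=-K_S^2$.
\end{prop}
\begin{proof}
The class $C_i+m_iK_i$ is the pullback of $C_{i-1}+m_iK_{i-1}$, which gives continuity.
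The slopes $-K_i^2$ decrease as $t$ increases. We have $u\ge0$ as $-K_i$ is effective.
The continuous function $(C_i+tK_i)^2$ has derivative $-2u$, and takes the values $2g-2$ at $0$ and $0$ at $t_0$.
If $q\le1$ then $K_0^2\ge0>K_S^2$, so $r\ge1$ and $m_r$ is a positive integer.
\end{proof}

When $S_0$ is a $\bP^1$-bundle, we have $u(t_0)=2b\in\bZ$; let $-e$ be the least self-intersection of a
section, and put $\delta=0$.
When $S_0=\bP^2$, let $f$ be the ruling of $S_1$ and put $\delta=t_0-m_1\in\frac13\bZ$, so that
$u(t_0-\delta)=9\delta$. In both cases the degree of $C\ra B$ is
$$k:=C\cdot f=2t_0+\delta.$$

A line bundle $N$ on $S$ with $h^0(N)\ge j+1$, where $j\le g-1$, yields a $g^j_{N\cdot C}$ on $C$.
Indeed, either the sections restrict injectively, or $N\cdot C\ge C^2=2g-2$ and the claim is trivial.
If $N\cdot f\ge0$ then $h^2(N)=0$, so $h^0(N)\ge\chi(N)$.

\subsection{Rational surfaces}
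\label{SS:rational}
Suppose $q=0$. For $K_S^2\le j\le8$, let $F_j$ be the pullback to $S$ of the anticanonical class of the surface
$S_i$ with $K_i^2=j$. Then $F_j\cdot F_l=\max(j,l)$ and $F_j\cdot f=2$. Define integers
$$\beta=C\cdot F_0,\qquad\alpha=C\cdot(F_1-F_0),\qquad\mu=C\cdot(F_0-F_{-1}).$$
Thus $\alpha\ge\mu\ge1$ are consecutive multiplicities. The function $u$ has positive slopes on $[0,\mu]$,
equals $\beta$ on $[\mu,\alpha]$, and has negative slopes on $[\alpha,t_0]$.
In particular $\beta\ge\mu$ and $\beta\ge9\delta$. Put $w=t_0-\alpha$. Then $w\ge\delta$, and
$w-\delta$ is an integer if $\delta>0$.

\begin{lemm} \label{lemm:rational}
Assume $g\ge3$. The curve $C$ has pencils of degrees
$$k=2\alpha+2w+\delta,\qquad\alpha+\beta,$$
and nets of degrees
$$\alpha+2\beta,\qquad k+\beta-\mu,\qquad C\cdot F_2.$$
Moreover $g-1\ge t_0\beta/2$, and
\begin{align}
\int_0^\alpha u&\ge\frac\beta2(2\alpha-\mu), \label{eqn:head}\\
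\int_\alpha^{t_0}u&\ge\max\Bigl\{\frac{\beta w}2,\
\frac\beta4(k-2\alpha)+\frac{3\delta}4(6w-\beta)\Bigr\}. \label{eqn:tail}
\end{align}
\end{lemm}
\begin{proof}
By Riemann-Roch, $f$ and $F_1$ have Euler characteristic two, while $F_1+F_0$, $f+F_{-1}$, and $F_2$ have
Euler characteristic three. The inequalities follow from concavity. For the last one, $u$ lies above the
broken line through $(\alpha,\beta)$, $(t_0-\delta,9\delta)$, $(t_0,0)$, which bounds an area
$\frac12\bigl(\beta(w-\delta)+9\delta w\bigr)$.
\end{proof}

\subsection{Elliptic ruled surfaces}
\label{SS:elliptic}
Suppose $q=1$, so $r=-K_S^2$. A stable bundle has no traceless endomorphisms, so the existence of $Z_0$
forces $e\ge0$. If $e=0$ then $S_0$ comes from a sum of line bundles of degree zero or from Atiyah's
nonsplit extension of $\cO_B$ by $\cO_B$. In either case $Z_0$ is a sum of two sections of square zero,
possibly equal. If $e\ge1$ the bundle splits, giving disjoint sections $\sigma$ and $\sigma'$
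of squares $-e$ and $e$. Here $\sigma$ is a fixed component of $|-K_0|=|\sigma+\sigma'|$, and
$C_0\cdot\sigma\ge0$ reads
\begin{equation} \label{eqn:be}
b\ge ek/2.
\end{equation}
Put $\kappa=k-m_1$, so that $\kappa\ge k/2$.

\begin{lemm} \label{lemm:elliptic}
Assume $g\ge3$. We have $\gamma\le2k$, $\gamma\le b+\kappa$, $2b\ge r$, and
$$g-1\ge b\kappa,\qquad g-1\ge\frac{rm_1}2+b(\kappa-1)\ge\frac{r(k-1)}2.$$
If $e=0$ then $b$ is an integer and $C$ has a net of degree $2b+\kappa$.
\end{lemm}
\begin{proof}
As $K_0^2=0$, the function $u$ is nondecreasing and equals $2b$ on $[m_1,k/2]$. With $u(1)=r$ and
concavity this gives $2b\ge r$ and the bounds on $g$. Pulling back a $g^1_2$ from $B$ gives $\gamma\le2k$.

Suppose $e=0$, and let $J\subset Z_0$ be a section through $p_1$. Then $C_0\equiv kJ+bf$.
A line bundle $N\equiv jJ+f$ has $\chi(N)=j+1$ and degree one on $J$. Twisting by $\Pic^0(B)$, we may assume
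$N|J=\cO_J(p_1)$. All sections of $N$ then vanish at $p_1$, and we obtain a $g^j_{jb+\kappa}$ for $j=1,2$.

Suppose $e\ge1$. Then $h^0(\sigma')=e+1$ and $C_0\cdot\sigma'=b+ek/2$. For $e=1$ we use $|\sigma'|$,
and for $e=2$ its members through $p_1$. For $e\ge3$ we have $2k\le b+\kappa$ by (\ref{eqn:be}).
\end{proof}

\section{From anticanonical triples to K3 surfaces}
\label{S:smooth}

Call a minimal triple {\em good} if one of the following holds:
\begin{enumerate}
\item[(a)] $q=0$, $K_S^2\ge-9$, and $S_0$ is $\bP^2$ or $\bF_e$ with $e\le2$;
\item[(b)] $q=1$ and $K_S^2\ge-10$;
\item[(c)] $q=1$, $e=0$, and $b\le9$.
\end{enumerate}

\begin{prop} \label{prop:smooth}
If $(S,Z,C)$ is good then $C\in\ocK_g$.
\end{prop}

We first reduce to the case where $Z$ is smooth.

\begin{lemm} \label{lemm:smoothZ}
A good triple has arbitrarily small deformations, compatible with the sequence of blow-ups, in which $Z$ is
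a smooth elliptic curve if $q=0$, and a union of two disjoint sections if $q=1$.
\end{lemm}
\begin{proof}
We begin by deforming $(S_0,Z_0)$ over a disc $\Delta$, so that $Z_0$ has the stated form away from
$0\in\Delta$ and $\cO(C_0)$ extends. Except on the Atiyah surface, a general member of $|-K_0|$ has this form, and we
move $Z_0$ in a pencil. Atiyah's bundle is the limit of $\eta_s\oplus\eta_{-s}$, where $s$ is a local
coordinate on $\Pic^0(B)$ at the origin: push the Poincar\'e bundle forward along $s\mapsto s^2$.
In this family $h^0(-K)=1$ is constant, so $Z_0$ extends.

The anticanonical divisors form a flat family over $\Delta$. After a finite base change it has a section
through $p_1$. Blow up this section, and subtract the exceptional divisor from the total transform of the family.
This gives a deformation of $(S_1,Z_1)$ of the same kind. Repeating, we obtain a deformation
$(\cS,\cZ)\ra\Delta$ of $(S_{r-1},Z_{r-1})$, with a line bundle $\cL$ extending $\cO(C_{r-1})$.

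The last exceptional curve meets $C$, so it is not a component of $Z$. Hence $p_r$ is a smooth point of the scheme $Z_{r-1}$.
Let $T$ be a small neighborhood of $\tau_0=(p_r,\cO_B)$ in $\cZ\times\Pic^0(B)$; it is smooth of dimension $2+q$.
For $\tau=(p,\xi)\in T$, blow up $p$ in its fiber of $\cS$. We obtain a surface $S_\tau$ with exceptional curve $E$, an
anticanonical divisor $Z_\tau$, and a line bundle
$$L_\tau=\cL\otimes\xi\otimes\cO(-m_rE).$$
Let $I$ be the space of pairs $(\tau,C')$ with $C'\in|L_\tau|$. We have $h^2(L_\tau)=0$ and $\chi(L_\tau)=g-q$.
The cohomology of the $L_\tau$ is thus computed by a map of vector bundles $A^0\ra A^1$ on $T$, and $I$ is cut out in
the projective bundle of lines in $A^0$ by $\mathrm{rank}(A^1)$ equations. Therefore
$$\dim_{(\tau_0,C)}I\ge(2+q)+(g-q)-1=g+1.$$

Consider a point $(\tau,C')$ near $(\tau_0,C)$ lying over $0\in\Delta$. The curve $C'$ is disjoint from
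$Z_\tau\simeq Z_{r-1}$, so
$$L_\tau|Z_\tau\simeq\xi\otimes\cO_{Z_{r-1}}\bigl(m_r(p_r-p)\bigr)$$
is trivial. If $q=1$, the horizontal part of $Z_{r-1}$ consists of two sections, counted with multiplicity.
One of them misses the smooth point $p_r$, and restricting to it shows that $\xi$ is trivial.
The map $p\mapsto\cO_{Z_{r-1}}(p)$ to the Picard scheme is an immersion at $p_r$: its
differential is dual to evaluation of sections of $\omega_{Z_{r-1}}\simeq\cO_{Z_{r-1}}$. Hence $p=p_r$.

Near $(\tau_0,C)$, the fiber of $I$ over $0\in\Delta$ is therefore $|C|$, which has dimension $g$ by (\ref{eqn:h0}).
So there are points of $I$ arbitrarily close to $(\tau_0,C)$ lying over $\Delta\setminus\{0\}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
Since $\ocK_g$ is closed, we may replace the triple by a deformation as in Lemma~\ref{lemm:smoothZ}.
Write $Z=J_1$ or $Z=J_1+J_2$, and $n_i=-J_i^2$. We claim that $1\le n_i\le9$.
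The lower bound is the Hodge index theorem. In cases (a) and (b), the upper bound follows from $\sum n_i=-K_S^2$.
In case (c), $n_i$ is the number of blow-ups centered on $J_i$. The corresponding multiplicities are positive, and
their sum is $b$ because $C\cdot J_i=0$.

Embed $J_i$ as a plane cubic and blow up $9-n_i$ of its points, to get a surface $Y_i$.
Translations act transitively on $\Pic^{n_i}(J_i)$, so we can glue $Y_i$ to $S$ along $J_i$ in such a way that the normal
bundles are dual. The result is a $d$-semistable K3 surface $X$ of type II, containing $C$ in its smooth locus with normal
bundle $K_C$.

Let $V'\subset V$ be as in Theorem~\ref{theo:Friedman}. The relative Douady space over $V$ has dimension at least
$$\dim V+\chi(K_C)=g+19$$
at $[C]$, and its fibers near $[C]$ have dimension at most $h^0(K_C)=g$.
It suffices to show that no neighborhood of $[C]$ lies over $V'$. If one did, then deformations of $C$ would exist
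over a nonempty open subset of the $19$-dimensional manifold $V'$, which we take to be small and connected.

Over $V'$ the component $S$ deforms with its double curves, and $\cO_S(C)$ extends to a line bundle $\cL$, as
$H^2(\cO_S)=0$. Define the period to be $\cL|J_1$ if $q=0$. If $q=1$, define it to be $(\cL|J_1)\otimes(\cL|J_2)^{-1}$,
where the ruling identifies $J_1$ with $J_2$. It is a line bundle of degree zero that varies holomorphically and
depends only on the topological class of $\cL$. It is trivial wherever $C$ deforms, as the nearby curves miss the double
curves. So it would be trivial on all of $V'$.

However, we may move $p_r$ to a nearby point $p$ of the anticanonical curve, and adjust the gluing by a translation to preserve
$d$-semistability. This changes the period by $\cO(\pm m_r(p_r-p))$, a contradiction.
\end{proof}

\section{Wahl's criterion over the gonality strata}
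\label{S:gonality}

\begin{theo} \label{theo:main}
Let $C$ be a smooth curve of genus $g\ge2$ and gonality
$$\gamma>\frac{g+15}4.$$
Then $C$ is a limit of curves on K3 surfaces if and only if its Wahl map is not surjective.
\end{theo}

We call $C$ a {\em spectral cover of degree $k$} if it belongs to an anticanonical triple with $q\ge2$ and
$\deg(C\ra B)=k$. The basic examples are Hitchin's spectral curves in the cotangent bundle of $B$ \cite{Hitchin};
there $S$ is the projective completion and $Z$ is twice the section at infinity.

\begin{theo} \label{theo:spectral}
Suppose that
$$\gamma>\max\Bigl\{\frac{g+104}{10},\ \sqrt{8g-8}\Bigr\}.$$
Then the Wahl map of $C$ fails to be surjective if and only if $C$ is a limit of curves on K3 surfaces or a
spectral cover of degree two, three, or four.
\end{theo}

The first term of the maximum is the larger one for $g\ge572$.
The hypotheses of the two theorems are the negations of
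\begin{align}
g-1&\ge4\gamma-16, \tag{A}\\
g-1&\ge\min\{10\gamma-105,\ \gamma^2/8\}, \tag{B}
\end{align}
respectively. As $\gamma\le(g+3)/2$, either hypothesis implies $g\ge11$ and $\gamma\ge7$.
Both theorems thus follow from the inclusion $\ocK_g\subset\cW_g$, Propositions~\ref{prop:triple} and \ref{prop:smooth}, and:

\begin{prop} \label{prop:bounds}
Let $(S,Z,C)$ be a minimal triple with $g\ge3$ that is not good. Then {\rm(A)} holds.
So does {\rm(B)}, unless $q\ge2$ and $k\le4$.
\end{prop}

We prove this separately for $q=0$, $q=1$, and $q\ge2$.

\subsection{Rational surfaces}
Suppose $S_0=\bF_e$ with $e\ge3$. Intersecting $C_0$ with the negative section gives $b\ge t_0(e-2)\ge k/2$.
By concavity $g-1\ge t_0u(t_0)/2\ge k^2/4\ge\gamma^2/4$, which implies (A) and (B).

Otherwise $K_S^2\le-10$. Then $\beta\ge u(1)\ge10$, and concavity gives
\begin{equation} \label{eqn:head10}
\int_0^\alpha u\ge5\alpha+\frac\beta2(\alpha-1)\ge10\alpha-5.
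\end{equation}
Recall that $\gamma\le\alpha+\beta$ and $\gamma\le k\le2\alpha+3w$.

We prove (A). If $\beta>6w$, then (\ref{eqn:head10}) and the first bound in (\ref{eqn:tail}) yield
$$g-1\ge10\alpha-5+3w^2=4(2\alpha+3w)-15+2(\alpha-1)+3(w-2)^2\ge4\gamma-15.$$
If $\beta\le6w$, the second bound in (\ref{eqn:tail}) yields
$$g-1\ge5\alpha+c\beta,\qquad c=\frac{\gamma-2}4.$$
The right-hand side is at least
$$\begin{array}{ll}
5+10c=5\gamma/2 & \text{if }\gamma\le11,\\[2pt]
5+c(\gamma-1)=4\gamma-17+(\gamma-9)(\gamma-10)/4\quad & \text{if }12\le\gamma\le17,\\[2pt]
4(\alpha+\beta)\ge4\gamma & \text{if }\gamma\ge18.
\end{array}$$
In each case the integer $g-1$ exceeds $4\gamma-17$.

We prove (B). If $\alpha\le\gamma/2$, then since $3t_0\ge k+\alpha$ we have
$$g-1\ge\frac{t_0\beta}2\ge\frac{(\gamma+\alpha)(\gamma-\alpha)}6\ge\frac{\gamma^2}8.$$
If $\alpha\ge\gamma-10$, then (\ref{eqn:head10}) gives $g-1\ge10\gamma-105$.
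In the remaining case $x=\gamma-10-\alpha$ is positive, $\beta\ge10+x$, and $\alpha\ge11+x$.
The slopes of $u$ are at least one until it reaches its maximum, so $u(t)\ge\min(9+t,10+x)$ on $[1,\alpha]$. Hence
\begin{align*}
g-1&\ge5+(10+x)(\alpha-1)-\frac{x^2}2\\
&=10\gamma-105+x\Bigl(\alpha-11-\frac x2\Bigr)\ge10\gamma-105.
\end{align*}

\subsection{Elliptic ruled surfaces}
Here $r\ge11$, so $b>5$; furthermore $e\ge1$ or $b\ge10$. We apply Lemma~\ref{lemm:elliptic}.

We prove (A). If $\kappa\ge4$ then $g-1\ge b\kappa\ge4(b+\kappa)-16$. If $k\le4$ then $g-1\ge11(k-1)/2\ge8k-16$.
Otherwise $\kappa=3$ and $m_1=k-3\ge2$, and
$$4\gamma-16\le2(b+3)+4k-16=2b+4m_1+2\le2b+\frac{11m_1}2\le g-1.$$

We prove (B). If $b,\kappa\ge10$ then $b\kappa\ge10(b+\kappa)-100\ge10\gamma-100$.
Otherwise $e\ge1$ or $b>\kappa$, and in both cases $b\ge k/2$.
Thus $b$ and $\kappa$ are both at least $\gamma/4$, and one of them is at least $\gamma/2$. Hence $b\kappa\ge\gamma^2/8$.

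\subsection{Spectral covers}
Suppose $q\ge2$; then $k\ge2$ as $g>q$. All slopes of $u$ are at least $-K_0^2=8(q-1)$. With the gonality bound
for $B$, this gives
$$g-1\ge(q-1)k^2,\qquad\gamma\le k\Bigl\lfloor\frac{q+3}2\Bigr\rfloor.$$
In particular $\gamma\le(g-1)/(2k)+2k$. This is convex in $k$, so for $5\le k\le\sqrt{g-1}$ it is at most
$\max\{(g+99)/10,\frac52\sqrt{g-1}\}$. This proves (B) for $k\ge5$.

The same two bounds give
$$g-1-(4\gamma-16)\ge(k-2)\bigl((q-1)k-8\bigr).$$
This proves (A) unless $q=2$ or $q=k=3$. For $q=2$ we have $g-1\ge k^2\ge8k-16\ge4\gamma-16$.

Suppose $q=k=3$ and (A) fails. As $t_0=3/2$, the multiplicities $m_1,\ldots,m_r$ equal one. So $r=Z_0\cdot C_0$ and
$g=19+r$. It follows that $\gamma=9$, $B$ is a plane quartic, and $r\le1$.
The discriminant of the equation of $Z_0$ along the fibers is a section of $-2K_B$, hence zero.
So $Z_0$ is the sum of twice a section $\sigma$ and some number $n$ of fibers, and $r=2\sigma\cdot C_0+3n$. This forces $r=n=0$.
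The barycenter of $C$ is a section of the affine bundle $S\setminus\sigma$, which is therefore a line bundle.
Its total space has trivial canonical class, so it is $K_B$. Now $C$ has an equation $y^3+a_2y+a_3=0$ with $a_i\in H^0(iK_B)$.
It is thus the complete intersection in $\bP^3$ of a cubic surface with the cone over $B$.
A line on the cubic meets $C$ in a scheme of length four, and projection from it gives $\gamma\le8$, a contradiction.
This completes the proof of Proposition~\ref{prop:bounds}. \qed

\medskip

The bound in Theorem~\ref{theo:main} cannot be lowered:

\begin{prop} \label{prop:sharp}
For each $g\ge49$ with $g\equiv1\pmod8$, there are curves in $\cW_g\setminus\ocK_g$ of gonality $(g+15)/4$.
\end{prop}
\begin{proof}
Write $g=4q-3$, with $q\ge13$ odd. Take a general curve $B$ of genus $q$ and a general $a\in H^0(2K_B)$.
The spectral curve $C=\{y^2=a\}$ is smooth of genus $g$. By the Castelnuovo-Severi inequality, a map $C\ra\bP^1$ that
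does not factor through $B$ has degree at least $2q-2$. Hence $\gamma=q+3=(g+15)/4$, and $C\in\cW_g$ by
Proposition~\ref{prop:triple}.

The pair $(B,[a])$ is determined by $C$ and one of its finitely many involutions. These curves therefore depend on
$(3q-3)+(3q-4)=6q-7$ moduli, whereas $\dim\ocK_g\le g+19=4q+16<6q-7$.
\end{proof}

\section{Brill-Noether general curves}
\label{S:BN}

\begin{theo} \label{theo:BN}
Let $C$ be a smooth curve of genus $g\ge16$ having no pencil and no net with negative Brill-Noether number.
The Wahl map of $C$ fails to be surjective if and only if $C$ lies on a K3 surface, is a Du Val curve, or is a Treibich curve.
\end{theo}
\begin{proof}
We have $\gamma=\lceil g/2\rceil+1\ge9$, and every net on $C$ has degree at least
$$\nu=\lceil2g/3\rceil+2.$$
By Proposition~\ref{prop:triple}, we need only show that if $C$ belongs to a minimal triple, then it is a Du Val or Treibich curve.
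Since (A) fails, Proposition~\ref{prop:bounds} gives $q\le1$.

Suppose $q=1$. Lemma~\ref{lemm:elliptic} gives $k\ge5$, hence $\kappa\ge3$, and
$$b\kappa\le g-1\le2\gamma-3\le2(b+\kappa)-3.$$
That is, $(b-2)(\kappa-2)\le1$. If $b\ge5/2$ this forces $b+\kappa\le7<\gamma$. So $b\le2$, and $e=0$ by (\ref{eqn:be}).
If $b=2$ there is a net of degree $\kappa+4\le(g+7)/2<\nu$. Thus $b=1$, and $C_0$ has intersection number one with each component of $Z_0$.
It is therefore smooth along $Z_0$, over which all the blow-ups take place. Hence $C\simeq C_0\equiv kJ+f$, and adjunction gives $k=g$.

Suppose $q=0$, and use the notation of Section~\ref{SS:rational}. We have
$$t_0\beta\le2g-2\le4k-6=8t_0+4\delta-6.$$
If $\beta\ge8$, then $\delta\ge3/2$, so $\beta\ge9\delta>12$ and $t_0\beta>8t_0+4\delta$, which is impossible. Thus $\beta\le7$.
We show that $\beta=1$.

If $\beta=2$, then (\ref{eqn:head}) gives $g\ge2\alpha-1$, so $\alpha+2\beta\le(g+9)/2$.
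If $\beta=3$, it gives $g\ge3\alpha-3$, so $\alpha+2\beta\le g/3+7$. Both numbers are less than $\nu$ when $g\ge16$,
contradicting Lemma~\ref{lemm:rational}.

Now let $4\le\beta\le7$. Assume first that $\delta>0$ and $\beta\ge6w$. Then $w<4/3$, and since $w-\delta$ is an integer and
$\delta\ge1/3$, we get $w=\delta$. So $\beta=9\delta$, which forces $\beta=6$, $w=2/3$, and $k=2\alpha+2$.
Adding (\ref{eqn:head}) and (\ref{eqn:tail}) gives $g-1\ge6\alpha-3\mu+2$. We obtain a net of degree
$k+\beta-\mu\le g/3+7<\nu$, a contradiction.

Hence $\delta=0$ or $\beta<6w$. Adding (\ref{eqn:head}) and (\ref{eqn:tail}) now gives
\begin{equation} \label{eqn:k}
k+2(\alpha-\mu)\le\frac{4g-4}\beta,
\end{equation}
with strict inequality if $\delta>0$. We also have
$$\gamma\le\alpha+\beta,\qquad\nu\le k+\beta-\mu,\qquad\alpha-\mu\ge\max(0,\gamma-2\beta).$$
Together these yield
\begin{equation} \label{eqn:sum}
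\gamma+\nu+\max(0,\gamma-2\beta)\le\frac{4g-4}\beta+2\beta.
\end{equation}
Substitute $\gamma\ge g/2+1$ and $\nu\ge2g/3+2$. For $\beta=7$, (\ref{eqn:sum}) gives $g\le17$, while (\ref{eqn:k}) and
$\gamma\le k$ give $g\ge22$. For $\beta=4,5,6$, (\ref{eqn:sum}) gives $g<17$. So $g=16$, $\gamma=9$, $\nu=13$, and (\ref{eqn:sum}) is an equality in all
three cases.

Every inequality used to derive (\ref{eqn:sum}) is then an equality. Thus $\delta=0$, the graph of $u$ is the broken line through
$(0,0)$, $(\mu,\beta)$, $(\alpha,\beta)$, $(k/2,0)$, and the invariants are
$$\begin{array}{c|ccc|cc}
\beta&\alpha&\mu&k&\text{first slope}&\text{last slope}\\ \hline
4&5&4&13&1&-8/3\\
5&4&4&12&5/4&-5/2\\
6&3&3&10&2&-3
\end{array}$$
The first two rows have slopes that are not integers. In the third the slope jumps from $0$ to $-3$ at $t=\alpha$, so the
multiplicity $C\cdot(F_2-F_1)$ also equals $\alpha$. There is then a net of degree $C\cdot F_2=\beta+2\alpha=12<\nu$.

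We conclude that $\beta=1$. Let $S_i$ be the surface with $K_i^2=1$. The integral class $P=C_i+\alpha K_i$ is nef and
$-K_i\cdot P=1$. So $P^2$ is odd and positive, and the Hodge index theorem gives $P=-K_i$.
Thus $S_i$ is a weak del Pezzo surface of degree one, hence a blow-up of $\bP^2$ at eight points, and
$$C_{i+1}=(\alpha+1)(3H-E_1-\cdots-E_8)-\alpha E_9.$$
The multiplicities at the later centers add up to $\beta=1$, so $C_{i+1}$ is smooth. Its genus is $\alpha+1$, and it is a Du Val curve.
\end{proof}

\begin{coro} \label{coro:K3}
A Brill-Noether general curve of genus $g>37$ lies on a K3 surface if and only if its Wahl map is not surjective and it is
neither a Du Val curve nor a Treibich curve.
\end{coro}
\begin{proof}
Ciliberto, Dedieu, and Sernesi \cite[\S2]{CDS} prove the following for canonical curves of Clifford index at least three and genus $g>37$.
If the curve is a hyperplane section of a K3 surface with at worst rational double points, then its Wahl map has corank one, and
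that surface is its only extension other than a cone. The proof of Proposition~\ref{prop:triple} gives
every such Du Val or Treibich curve a birationally ruled extension that is not a cone. So these curves lie on no K3 surface,
and Theorem~\ref{theo:BN} applies.
\end{proof}

\begin{rema}
The argument for Theorem~\ref{theo:BN} does not extend to genus $15$. The numerical type of a plane curve of degree $19$, with nine sextuple
points and one triple point on a cubic, passes all the tests of Lemma~\ref{lemm:rational}.
We have not determined whether such curves can be Brill-Noether general.
\end{rema}

\end{document}
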